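\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\oK}{\overline K}\newcommand{\oV}{\overline V}
\newcommand{\del}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Spec}{Spec}
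\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\geq}{\geqslant}\renewcommand{\leq}{\leqslant}

\begin{document}
\title{Self-dual Einstein fillings of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to homeomorphism the asymptotically hyperbolic self-dual
Einstein $4$-manifolds whose conformal infinity is a lens space. No
assumption is made on the symmetry of the metric, the conformal structure at
infinity or the topology of the interior. Every such manifold is homeomorphic
to the minimal resolution of a cyclic quotient singularity with $c_1<0$. In
particular, a resolution of a cyclic quotient singularity carries such a
metric if and only if $c_1<0$. For asymptotically hyperbolic metrics this
answers a question of Calderbank and Singer.

The proof extracts an algebraic curve from the quantum cohomology of a
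completion of the twistor space. The dual graph of a degeneration of this
curve replaces the missing torus action, and the Hirzebruch--Jung continued
fraction can be read off from it.
\end{abstract}
\maketitle

\section{Introduction and main theorems}

Let $p>q>0$ be coprime and let $\Gamma\subset U(2)$ be generated by
$\mathrm{diag}(e^{2\pi i/p},e^{2\pi iq/p})$. The link of $\C^2/\Gamma$ is the
lens space $L(p,q)=S^3/\Gamma$. It bounds a compact neighbourhood $X_{p,q}$
of the exceptional divisor in the minimal resolution. This divisor is a chain
of spheres with self-intersections $-e_1,\ldots,-e_k$, where
\begin{equation}\label{cf}
\frac pq=[e_1,\ldots,e_k]:=e_1-\frac1{e_2-}\cdots\frac1{e_k},\qquad e_j\geq2.
\end{equation}
When every $e_j=2$ we have $c_1=0$, and the resolution carries the
hyperk\"ahler gravitational instantons of type $A_{p-1}$. When every
$e_j\geq3$ we have $c_1<0$, and Calderbank and Singer~\cite{CS} constructed
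complete self-dual Einstein (SDE) metrics of negative scalar curvature on the
interior of $X_{p,q}$. Their metrics are \emph{asymptotically hyperbolic}
(AH): after multiplication by the square of a boundary defining function they
extend to smooth riemannian metrics on the compact manifold.

These metrics are invariant under a $2$-torus. Calderbank and Singer showed
that $c_1<0$ is necessary within the toric class, and asked whether the
condition comes from the symmetry or holds for SDE metrics in general. For
hyperk\"ahler ALE spaces the corresponding problem was solved by
Kronheimer~\cite{Kro}: the group at infinity determines the manifold. Our
main result is a topological counterpart of his theorem for negative scalar
curvature.

\begin{result}\label{thmA}
Let $X$ be a compact connected oriented smooth $4$-manifold with oriented
boundary $L(p,q)$, and suppose that its interior carries an AH Einstein metric
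with $W^+=0$. Then every $e_j$ in \eqref{cf} is at least $3$, and the identity
of $L(p,q)$ extends to a homeomorphism from $X$ to $X_{p,q}$.
\end{result}

Together with~\cite{CS}, this determines which lens spaces are SDE conformal
infinities. If a single $2$ occurs in the continued fraction, then no
conformal structure on $L(p,q)$ has a filling with $W^+=0$, on any manifold.
Otherwise there are infinite-dimensional families of fillings, and all of them
have the same topology. Applied to resolutions, the theorem gives the
following.

\begin{result}\label{thmB}
A resolution of $\C^2/\Gamma$, not necessarily minimal or toric, admits an AH
Einstein metric which is self-dual for one of the two orientations if and only
if $c_1<0$.
\end{result}

For example, the manifolds underlying the $A_n$ instantons, $n\geq1$, carry no
AH SDE metric.

The earlier results closest to these require symmetry or additional
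hypotheses. Toric SDE metrics are known locally by work of Calderbank and
Pedersen~\cite{CP}, and Araneda, Lucietti and Rallabhandi~\cite{ALR} have
characterized the multipole metrics of~\cite{CS} among toric ones which are
conformally ALE. Gursky, McKeown and Tyrrell~\cite{GMT} give obstructions
which involve invariants of the conformal structure at infinity. Fine and
Panov~\cite{FP} proved that an embedded minimal surface in a negative Einstein
manifold with $W^+=0$ has $\chi(\Sigma)+\Sigma\cdot\Sigma<0$. This accounts
for the toric obstruction, since the invariant spheres are totally geodesic.
Without symmetry, however, a minimal sphere may have double points, and the
inequality no longer restricts its homology class.

We do use the setting of Fine and Panov. They call the Levi-Civita connection
on $\Lambda^+$ \emph{definite} if its curvature is nonzero on every tangent
$2$-plane. This is an open condition, satisfied by Einstein metrics with
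$W^+=0$ and nonzero scalar curvature, and it is all that our proof requires.

\begin{result}\label{thmC}
The conclusions of Theorem~\ref{thmA} hold for any AH metric whose sectional
curvatures tend to $-1$ and whose Levi-Civita connection on $\Lambda^+$ is
definite.
\end{result}

By a construction of Reznikov~\cite{Rez}, the twistor space of such a metric
is a symplectic $6$-manifold, and it has $c_1=0$. Its end can be made toric
even though its interior has no symmetry. In Section~\ref{s:completion} we
attach a toric cap to this end. In Section~\ref{s:curve} we show that the
quantum cohomology of the result defines an algebraic curve $C$ of genus
$b_2(X)$ over a field of power series. In Section~\ref{s:graph} we study the
dual graph of the stable reduction of $C$. It maps to the plane, and the
antipodal map of the twistor space forces it to be a ladder. The slopes
$c_0,\ldots,c_{k+1}$ of the edges along one side of the ladder satisfy
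\[
c_{j-1}+c_{j+1}=(2+\ell_j)\,c_j ,
\]
where $\ell_j$ is the length of the $j$th edge. The inequality $e_j\geq3$ thus
expresses the positivity of a length. The theorems are deduced in
Section~\ref{s:proofs}.

Capping a filling and counting rational curves is a strategy of Gromov and
McDuff~\cite{McD}, used by Lisca~\cite{Lis} for four-dimensional symplectic
fillings of lens spaces. For a \emph{toric} Calabi--Yau threefold, a curve
whose residues compute the three-point function is familiar from local mirror
symmetry~\cite{CKYZ,HV}. What is new here is that such a curve exists when only
the end is toric; no mirror theorem is used. Holomorphic curves in the twistor
spaces of AH metrics were studied, for another purpose, by Fine~\cite{Fin}.

We do not determine the smooth structure of $X$, and we do not treat
non-cyclic groups or complete metrics which are not AH.

\subsection*{A note on orientations}
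Resolutions have their complex orientation, and $L(p,q)$ is oriented as the
boundary of $X_{p,q}$. The metrics of~\cite{CS} then have $W^+=0$; they are
self-dual for the opposite orientation. Cohomology has rational coefficients
unless others are indicated.

\section{Twistor spaces and their completions}\label{s:completion}

From now on $X$ carries a metric as in Theorem~\ref{thmC}.

\subsection{The symplectic form}
Let $Z$ be the unit sphere bundle of $\Lambda^+$ and let $F$ be the class of a
fibre. The curvature of the vertical tangent bundle is a closed $2$-form
$\omega$, which we normalize by $\omega(F)=2$. It is symplectic because the
connection is definite. The connection has negative sign in the sense
of~\cite{FP}, as it does near infinity, so $c_1(Z,\omega)=0$~\cite[\S2]{FP}.
The antipodal map $\iota$ of the fibres satisfies $\iota^*\omega=-\omega$.

We may assume that $X$ agrees with $\cH^4/\Gamma$ outside a compact set, where
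$\cH^4$ is hyperbolic space. Indeed, in a collar the metric is
$t^{-2}(dt^2+g_0+O(t))$. For very small $t$, replace it by
$t^{-2}(dt^2+g(t))$, where $g(t)$ moves from $g_0$ to the round metric slowly
as a function of $\log t$, and then join this to the hyperbolic metric. The
curvature stays as close to $-1$ as we please, so the connection remains
definite.

\subsection{The toric model}
The twistor space of $\cH^4$ is symplectically the small resolution of the
conifold~\cite{FP}. Its toric structure is as follows. The hamiltonian of a
Killing field is the self-dual part of its derivative, viewed as a function on
the twistor space. At distance $r$ from the origin, the moment maps $\mu_\pm$
of the two $SU(2)$ factors of $SO(4)$ therefore have norms $\cosh^2(r/2)$ and
$\sinh^2(r/2)$. Let $m=(m',m'')$ be the moment map of the diagonal torus
$\R^2/\Z^2\subset U(2)$, and put $h=|\mu_+|$. Then $(m,h)$ is a toric moment
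map, with image
\[
h\geq\phi_0(m):=\tfrac12\max\bigl(|m'+m''|,\ |m'-m''|+2\bigr).
\]

Division by $\Gamma$ replaces the weight lattice $\Z^2$ in the $m$-plane by
\[
M=\{(a,b)\in\Z^2: a+qb\equiv0 \bmod p\},
\]
on which the area form $u\wedge u'=\det(u,u')/p$ is unimodular. The vectors
$w=(p,0)$ and $w'=(0,p)$ are primitive in $M$. The corner locus of $\phi_0$
consists of the \emph{central edge} from $(-1,-1)$ to $(1,1)$, with slope
$w+w'$; two rays from $(1,1)$, with slopes $w$ and $w'$; and the negatives of
these rays.

\subsubsection{Definition}
Our graphs have bounded edges and \emph{legs}; legs are oriented outwards. A
\emph{flow} is an odd function on oriented edges and legs whose outgoing
values sum to zero at each vertex. A \emph{cycle} is a flow vanishing on the
legs. A \emph{current} is a function on the legs with sum zero. Given lengths
$\ell_e$, the \emph{energy form} on flows is $(r,r')=\sum_e\ell_er_er'_e$.

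A \emph{balanced map} $m$ to the plane is one which sends each edge to a
segment with displacement $\ell_eu_e$, where the \emph{slopes} $u_e\in M$ form
a flow. The \emph{moment} $m\wedge u_e$ is constant along $e$, and the moments
also form a flow.

\medskip
The rays with slopes $\pm w$ have moment $-1$, and those with slopes $\pm w'$
have moment $1$.

\subsection{Splitting the rays}\label{ss:split}
Choose a basis $\eps_1,\eps_2$ of $M$ with $\eps_1\wedge\eps_2=1$, neither
vector being parallel to $w$ or $w'$, and let $m_1,m_2$ be the associated
coordinates. A primitive vector $u\neq\pm\eps_1,\pm\eps_2$ is a sum $u'+u''$
of its Farey parents, which lie in the same closed quadrant and satisfy
$u'\wedge u''=\pm1$. Cut a ray of slope $u$ at a distant rational point and
continue it by two rays with slopes $u'$ and $u''$; do the same to its
negative. Repeat until all rays are parallel to the axes.

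We obtain a trivalent tree $\cT$ with a balanced map to the plane, symmetric
under $m\mapsto-m$. If each cut is made far enough beyond the previous ones,
the map is injective apart from transverse double points in the interiors of
edges and rays. We call these \emph{crossings}. We also require that
\begin{equation}\label{long}
\text{the four edges adjacent to the central edge have length greater than }1.
\end{equation}
Let $J$ and $J'$ be the sets of legs descended from the rays of slope $w$ and
$w'$, and write $\bar\jmath$ for the negative of the leg $j$. The set of all
legs is $J\cup J'\cup\bar J\cup\bar J'$, and $|J|,|J'|\geq2$.

Choose a rational $R$ such that the square $|m_1|,|m_2|\leq R$ has all
vertices and crossings in its interior. Number its sides $m_1=R$, $m_2=R$,
$m_1=-R$, $m_2=-R$ from $1$ to $4$. Each leg ends on one side, and its length
is measured up to that side.

\subsection{The completion}\label{ss:V}
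Let $\phi$ be the convex piecewise linear function which equals $\phi_0$ near
the origin and whose differential jumps by $\pm(\,\cdot\wedge u_e)$ across
each edge of $\cT$. Consider the toric space with moment polyhedron
\[
\Delta=\{(m,h): |m_1|,|m_2|\leq R,\ h\geq\phi(m)\}.
\]
It is smooth except over the central edge and the crossings. We remove these
singularities in two ways.

First, if the cuts are distant enough, the space contains an arbitrarily large
neighbourhood of the central fibre in the twistor space of $\cH^4/\Gamma$.
Replace this by the corresponding compact part of $Z$, which we again denote
by $Z$.

Second, near a crossing of slopes $u,u'$, the space is the quotient of the
conifold by a cyclic group of order $|u\wedge u'|$. The punctured conifold is
$SO(4)$-equivariantly symplectomorphic to $T^*S^3$ minus its zero section.
Since $u$ and $u'$ are primitive, the group acts freely on this space, and
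hence on $S^3$. Replace the singular point by the zero section of $T^*L$,
where $L$ is the quotient of $S^3$. This is the conifold smoothing
of~\cite{STY}.

Let $(V,\omega)$ be the resulting symplectic manifold, and let
$D_1,\ldots,D_4$ be the divisors over the sides of the square. For $h$ large,
$V$ is holomorphically a product of $S=\PP^1\times\PP^1$ with a punctured
disc. Cutting $\Delta$ by a high plane parallel to one of its lower facets
closes up the puncture and gives a closed symplectic manifold $\oV$. The new
divisor is a copy of $S$ with trivial normal bundle, and its complement is
diffeomorphic to $V$.

The antipodal map extends to an anti-symplectic diffeomorphism $\iota$ of $V$
which covers $m\mapsto-m$ on the toric part. To see this, lift the symmetry of
$\Delta$ to an anti-symplectic involution of the toric space, and make the
smoothings symmetrically. Near $\del Z$ this involution differs from the
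antipodal map by an equivariant symplectomorphism preserving the moment map.
That is the time-one flow of a function of $(m,h)$, which can be cut off.

\subsection{Cohomology}
Each $D_i$ has a product neighbourhood in $V$. It is a ruled surface over $\C$
with one singular fibre, a chain of spheres whose nodes are the ends of the
legs on side $i$. If the leg $j$ ends on side $1$ or $3$, let $E_j$ be the
class of the part of this chain between $j$ and $D_2$. If it ends on side $2$
or $4$, use $D_1$ in place of $D_2$. In $D_i$ the $E_j$ are orthogonal
exceptional classes; $D_i$ is a deformation of $\PP^1\times\C$ blown up at
points of distinct fibres. Put $L_j=E_j$ on sides $1,4$ and $L_j=-E_j$ on
sides $2,3$. Reading areas from $\Delta$ gives
\begin{equation}\label{legarea}
\omega(L_j)=(\text{moment of }j)\pm R,
\end{equation}
with the same choice of sign.

Restriction $H^{\mathrm{ev}}(V)\to H^*(S)$ is onto. Write its kernel as
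$I=I_1\oplus I_2$, with $I_n\subset H^{2n}(V)$. By the Gysin sequence,
\begin{equation}\label{gysin}
H^{\mathrm{ev}}(V)=H^{\mathrm{ev}}(\oV)/(S),\qquad I=\mathrm{Ann}(S)/(S).
\end{equation}
Poincar\'e duality therefore gives a perfect pairing $\ip{\cdot,\cdot}$
between $I_1$ and $I_2$. In particular $\int\alpha\beta\gamma$ is defined for
$\alpha,\beta\in I_1$ and $\gamma\in H^2(V)$. For $\alpha\in I_1$ put
$\alpha_j=\alpha(L_j)$. We regard $H^2(X)=H^2(X,\del X)$ as a subspace of
$I_1$, by pulling back to $Z$ and extending by zero.

\begin{prop}\label{p:coh}
We have $c_1(V)=D_1+\cdots+D_4$. There is a splitting $I_1=H^2(X)\oplus\cF$
such that $\alpha\mapsto(\alpha_j)$ identifies $\cF$ with the space of
currents, and hence with the space of flows on $\cT$. Moreover:
\begin{enumerate}
\item[(i)] $\int\alpha\beta\gamma=(\alpha\cdot\beta)\,\gamma(F)$ for
$\alpha,\beta\in H^2(X)$, and $\int\alpha\beta\omega=0$ for
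$\alpha\in H^2(X)$, $\beta\in\cF$;
\item[(ii)] $F=-\sum_{j\in J\cup\bar J}L_j$, and
$\int\alpha\beta\omega=-(\alpha,\beta)_\cT$ for $\alpha,\beta\in\cF$ with
$\alpha(F)=0$;
\item[(iii)] $H^2(V)\to H^2(D_i)$ is onto, and
$\int\alpha\beta D_i=-\sum\alpha_j\beta_j$ for $\alpha,\beta\in I_1$, the sum
being over the legs on side $i$;
\item[(iv)] $I_2=H^2(V)\cup I_1$;
\item[(v)] every class in $H^2(Z;\Z)$ extends to an integral class
$\alpha\in I_1$, and the $\alpha_j$ can be chosen to depend only on its
restriction to $\del Z$. In particular $F$ is primitive in
$H_2(V;\Z)/\mathrm{torsion}$.
\end{enumerate}
\end{prop}

\subsubsection{Proof}
The hypersurfaces along which we glued are $S^2$-bundles over lens spaces.
They have $H^1=0$, so a class in $H^2(V)$ is the same as a compatible
collection of classes on the pieces. On the toric part, $c_1$ is the sum of
all the facets, and the sum of the lower facets is a principal divisor. On the
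other pieces $c_1=0$. This gives $c_1(V)$.

Classes on the toric part correspond to infinitesimal parallel displacements
of the facets of $\Delta$, modulo translations. Those vanishing on $S$ are
obtained by fixing the square and adding a constant to $\phi$ on each domain
of linearity. The jump of the constants across an edge is the change in its
moment. The class extends over $T^*L$ precisely when the jump along each of
the two edges is the same before and after the crossing, that is, when the
jumps form a flow on $\cT$. It then has a unique extension over $Z$ as a
multiple of $\omega$. These classes make up $\cF$. The splitting follows from
$H^2(Z)=H^2(X)\oplus\Q\omega$, and \eqref{legarea} shows that $\alpha_j$ is
the value of the flow on $j$.

Part (i) is integration over the fibres of $Z$; note that $[\omega]^2$ is
pulled back from $H^4(X)=0$.

Under the displacements above, $\omega(F)$ remains $p$ times the length of the
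central edge, which is minus the sum of the moments of the rays $\pm w$. So the
first identity of (ii) holds on $I_1$. It also holds on $D_1$ and $D_2$, which
span a complement. If $\alpha(F)=0$ then $\alpha$ is supported in the toric
part, so $\int\alpha\beta\omega$ is the second derivative of the volume of the
truncated polyhedron in the directions $\alpha,\beta$. This is minus the
second derivative of $\int\phi\,dm_1dm_2$, to which an edge $e$ contributes
$\ell_e\alpha_e\beta_e$.

For (iii), a class $\alpha\in I_1$ restricts to $-\sum\alpha(E_j)E_j$ on
$D_i$, and a current can be prescribed freely on one side. The $E_j$ and the
restriction of an adjacent divisor span $H^2(D_i)$.

If $\alpha\in I_1$ is orthogonal to $H^2(V)\cup I_1$, then every $\alpha_j=0$
by (iii). So $\alpha\in H^2(X)$, and $\alpha=0$ by (i), because the
intersection form of $X$ is nondegenerate. This proves (iv).

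Finally, $H^2(\del Z;\Z)$ is generated by the four facets which meet $\del Z$.
Integer constants on these give an integer flow on the five central edges of
$\cT$. Extend it to an integer flow on $\cT$. The corresponding integral class
on the toric part is torsion on each link $S^2\times L$, so it extends over
$T^*L$. Mayer--Vietoris gives the required extension. Since $X$ has a
spin$^c$ structure, $Z$ has an integral class of degree $1$ on $F$. \qed

\section{The mirror curve}\label{s:curve}

\subsection{The quantum product}
Let $H=H_2(V;\Z)/\text{torsion}$, with monomials $Q^A$ for $A\in H$. Put
$d_i(A)=A\cdot D_i$ and $G=\{A:d(A)=0\}$. The rulings $B,B'$ of $S$ have
degrees $(1,0,1,0)$ and $(0,1,0,1)$. Choose $A_1,A_2$ among the $E_j$, of
degrees $(1,0,0,0)$ and $(0,1,0,0)$, and set
\[
s_1=Q^{A_1},\quad s_2=Q^{A_2},\quad s_3=Q^{B-A_1},\quad s_4=Q^{B'-A_2}.
\]
As $\omega$ is rational, we can write $G=G_0\oplus\Z A_0$ with
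$\omega(G_0)=0$ and $\omega(A_0)>0$. Our ground field is
\[
K=\C(G_0)((Q^{A_0})),\qquad \val Q^A=\omega(A).
\]
Each $\alpha\in H^2(V)$ defines a derivation of $K[s]=K[s_1,\ldots,s_4]$ by
$\del_\alpha Q^A=\alpha(A)Q^A$. These derivations commute and extend uniquely
to algebraic extensions.

We use the genus zero Gromov--Witten invariants of $\oV$ as in~\cite{MS}; in
dimension six semipositivity is automatic. Take an almost complex structure
which is toric near $S$ and the $D_i$. Every holomorphic sphere has
$A\cdot S\geq0$, and we keep only the classes with $A\cdot S=0$. A stable map
in such a class either avoids a neighbourhood of $S$ or lies in a parallel
copy of $S$. Each of its components has $d_i\geq0$, by positivity of
intersections and because $D_i\subset V$ has trivial normal bundle. Hence
\begin{equation}\label{inside}
\text{a stable map with $d_i=0$ which meets $D_i$ is contained in $D_i$.}
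\end{equation}

Quantum multiplication by $S$ is now the cup product. By \eqref{gysin} we
obtain a commutative associative algebra and an ideal
\[
\cA=H^{\mathrm{ev}}(V)\otimes K[s],\qquad \cI=I\otimes K[s].
\]
They are graded by $\deg s_i=1$ and $\deg H^{2n}=n$. The perfect pairing on
$\cI$ has degree $-3$ and satisfies $\ip{af,g}=\ip{f,ag}$. Products without
an integral sign or a cup will be quantum products. Modulo the $s_i$, the
structure constants differ from the classical ones by terms of positive
valuation. Proposition~\ref{p:coh}(iv) therefore shows that $H^2(V)$ generates
$\cA$ and that $\cI=\cA I_1$. For $\alpha,\beta\in I_1$ and
$\gamma\in H^2(V)$,
\begin{equation}\label{classical}
\ip{\alpha,\beta\gamma}=\int\alpha\beta\gamma+
(\text{an element of $K$ of positive valuation}).
\end{equation}

The structure constants count curves meeting a compact cycle in $V$, so they
do not depend on the cut used to form $\oV$. Reversing the almost complex
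structure changes the orientation of a moduli space by the parity of its
complex dimension. Thus $\iota$ induces a ring automorphism of $\cA$, given by
$Q^A\mapsto Q^{-\iota_*A}$ and by $(-1)^n\iota^*$ on $H^{2n}$. It preserves
valuations, exchanges $D_1$ with $D_3$ and $D_2$ with $D_4$, and acts by $-1$
on $H^2(X)$.

For the rest of this section we extend scalars to the algebraic closure $\oK$.

\subsection{Two computations}

\begin{lem}\label{l:bat}
$D_1D_3=s_1s_3$ and $D_2D_4=s_2s_4$.
\end{lem}

\subsubsection{Proof}
The divisors $D_1,D_3$ are disjoint. By the divisor axiom, a class
contributing to their product has $d_1,d_3\geq1$. The grading then forces
$d=(1,0,1,0)$, and the coefficient counts spheres through a point. Take the
point near $S$. There is exactly one such sphere, a ruling in a copy of $S$,
and it is regular. The second relation is proved in the same way. \qed

\medskip
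The classes $\xi_1=D_1-D_3$ and $\xi_2=D_2-D_4$ lie in $I_1$, so
$\cA/\cI$ is obtained from $\oK[s]$ by adjoining square roots of $s_1s_3$ and
$s_2s_4$. The next lemma has an evident analogue for each side of the square.

\begin{lem}\label{l:div}
Invert $s_3$. The subscheme $\{D_3=0\}$ of $\Spec\cA$ has one component in
$\Spec\cA/\cI$ and one further component $P_j$ for each leg $j$ on side $1$.
On $P_j$ we have $D_2=-Q^{E_j}$. At the generic point of each of these
components, the local ring of $\cA$ is a discrete valuation ring with
uniformizer $D_3$.
\end{lem}

\subsubsection{Proof}
Consider the surjection $\cA\to H^*(D_1)\otimes\oK[s_2,s_3^{\pm1},s_4]$ given
by restricting to $D_1$ and setting $s_1=0$. We claim that its kernel is
$(D_3)$. It contains $(D_3)$, because by \eqref{inside} a stable map meeting
both $D_1$ and $D_3$ has $d_1>0$. Conversely $s_1\in(D_3)$ by
Lemma~\ref{l:bat}. If a cohomology class $\beta$ restricts to zero, then
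$D_1\cup\beta=0$, so $D_1\beta=s_1a$ for some $a\in\cA$ by the divisor axiom.
Multiplication by $D_3$ gives $s_3\beta=aD_3$, proving the claim.

By \eqref{inside} and the product structure near $D_1$, multiplication by
$D_2$ on $\cA/(D_3)$ is computed by the Gromov--Witten invariants of the ruled
surface $D_1$. The only classes with $d_2>0$ which contribute are $B'$ and the
$E_j$, each with invariant $1$. Thus for $\beta\in H^2(D_1)$,
\[
D_2\beta=\sum_j\beta(E_j)\,Q^{E_j}E_j+\beta(B')\,s_2s_4 .
\]
The eigenvalues of $D_2$ are therefore the $-Q^{E_j}$ and
$\pm\sqrt{s_2s_4}$. They are distinct, so $\cA/(D_3)$ is generically reduced,
with the stated components. The local ring of $\cA$ at one of their generic
points has dimension one, and its maximal ideal is generated by $D_3$. \qed

\subsection{The curve}
Let $\Omega$ be an algebraic closure of $\oK(s)$. A \emph{character} is a
$\oK[s]$-algebra homomorphism $\lambda\colon\cA\to\Omega$. The following is
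the lagrangian property of the spectrum of quantum cohomology, due to Givental
and Kim~\cite{GK}.

\begin{lem}\label{l:lag}
For every character and every $\alpha\in H^2(V)$ we have
$\lambda(\alpha)=\del_\alpha\lambda(c_1)$.
\end{lem}

\subsubsection{Proof}
Let $[\beta]$ be the matrix of multiplication by $\beta$, and let $\Pi$ be the
projection, of rank $n$, onto the generalized eigenspace of $\lambda$. Then
$n\lambda(\beta)=\tr\Pi[\beta]$. Since $\del_\alpha\Pi$ is off-diagonal with
respect to $\Pi$, we have
$n\del_\alpha\lambda(\beta)=\tr\Pi\,\del_\alpha[\beta]$. This is symmetric in
$\alpha,\beta$ by the divisor axiom. Now $\del_{c_1}$ is the Euler operator in
$s$ and $\lambda(\alpha)$ is homogeneous of degree one, so
$\del_\alpha\lambda(c_1)=\del_{c_1}\lambda(\alpha)=\lambda(\alpha)$. \qed

\medskip
Put $x=D_1/s_1$ and $y=D_2/s_2$. By Lemma~\ref{l:bat},
\[
c_1=W:=s_1x+s_2y+s_3x^{-1}+s_4y^{-1}.
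\]
Taking $\alpha=D_i$ in Lemma~\ref{l:lag} shows that, for every character,
\begin{equation}\label{legendre}
\xi_1\frac{\del\log x}{\del s_i}+\xi_2\frac{\del\log y}{\del s_i}=0
\qquad(i=1,\ldots,4).
\end{equation}

Call a component of $\Spec\cA$ \emph{principal} if it contains some $P_j$, for
any side. By Lemma~\ref{l:div} such a component is generically reduced,
$(\xi_1,\xi_2)$ is not identically zero on it, and $(x,y)$ is not constant. By
\eqref{legendre}, its image under $(x,y)$ is a curve over $\oK$.

\subsubsection{Definition}
The \emph{mirror curve} $C$ is the smooth projective model of the union of
these plane curves. Its \emph{punctures} are the zeros and poles of $x$ and
$y$.

\medskip
The curve and the functions $x,y$ are defined over $K$. Regard $W$ as a
function on $C$ depending linearly on $s$. Let $\cN\subset C\times\mathbb A^4$
be the zero locus of $dW$, after the base divisor of this linear system has
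been removed. It is a vector bundle of rank $3$ over $C$. By a \emph{critical
point} we mean a point $c\in C(\Omega)$ in the generic fibre of
$\cN\to\mathbb A^4$. Critical points are simple zeros of $dW$, by Bertini's
theorem.

By \eqref{legendre}, a character $\lambda$ on a principal component gives a
critical point $c$. By Lemma~\ref{l:lag},
\begin{equation}\label{eigen}
\lambda(\gamma)=(\del_\gamma W)(c)\qquad(\gamma\in H^2(V)),
\end{equation}
for any extension of $\del_\gamma$ to the local ring of $c$. The right side is
a rational function of $(c,s)$, and $H^2(V)$ generates $\cA$. Hence $\cN$ is
birational to the union of the principal components. Elements $a\in\cA$ are
integral over $\oK[s]$, so they define regular functions $a(c)$ on the smooth
variety $\cN$.

\begin{lem}\label{l:punct}
The punctures are in bijection with the legs. At the puncture of a leg $j$ on
side $i$, the function $D_i$ has a simple pole. If $i=1,3$ then
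$D_2=-Q^{E_j}$ there, and if $i=2,4$ then $D_1=-Q^{E_j}$.
\end{lem}

\subsubsection{Proof}
At a given puncture, suppose that $x$ has the highest order of pole among
$x^{\pm1},y^{\pm1}$; the other cases are symmetric. Then $s_2,s_3,s_4$ are
coordinates on the fibre of $\cN$ over the puncture, and $D_3=s_3/x$ vanishes
on it. This fibre therefore dominates a component of $\{D_3=0\}$. At the
generic point of that component $\Spec\cA$ is regular, by Lemma~\ref{l:div}.
So the component is some $P_j$, and $\cN\to\Spec\cA$ is an isomorphism there.
Conversely, each $P_j$ is the image of a unique divisor of $\cN$, and $x$ has
a pole along that divisor. \qed

\subsection{Differentials}
For $\alpha\in I_1$, extend $\del_\alpha$ to the function field of $C$ and put
\begin{equation}\label{eta}
\eta_\alpha=(\del_\alpha\log D_1)\,d\log y-(\del_\alpha\log D_2)\,d\log x .
\end{equation}
Two extensions differ by a vector field on $C$, so $\eta_\alpha$ is independent
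of the choice. Near any point we may use an extension which kills a local
coordinate. This shows that $\eta_\alpha$ is everywhere a regular linear
combination of $d\log x$ and $d\log y$. It thus lies in the space
$\Omega^1_{\log}$ of differentials on $C$ with at most simple poles at the
punctures. By Lemma~\ref{l:punct}, its residue at the puncture $j$ is
$\alpha_j$.

\begin{thm}\label{t:curve}
The curve $C$ is connected and has genus $b_2(X)$. The map
$\alpha\mapsto\eta_\alpha$ is an isomorphism
$I_1\otimes\oK\to\Omega^1_{\log}$, and for $\alpha,\beta\in I_1$ and
$a\in\cA$,
\begin{equation}\label{res}
\ip{\alpha,\beta a}=-\sum_{c\ \mathrm{critical}}
a(c)\Res_c\frac{\eta_\alpha\eta_\beta}{dW}.
\end{equation}
\end{thm}

\subsubsection{Proof}
The residues $(\alpha_j)$ range over all currents, and every component of $C$
contains a puncture. By the residue theorem, $C$ is connected.

At a critical point $dW=\xi_1d\log x+\xi_2d\log y$ vanishes, so there is a
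nonzero covector $\theta$ with $d\log y=\xi_1\theta$ and
$d\log x=-\xi_2\theta$. For $\alpha\in I_1$ we have
$\del_\alpha W=\xi_1\del_\alpha\log D_1+\xi_2\del_\alpha\log D_2$, because
$\alpha(B)=\alpha(B')=0$. So \eqref{eigen} gives
$\alpha(c)\theta=\eta_\alpha(c)$. For $\eta\in\Omega^1_{\log}$ and
$f,g\in\cI$, put
\[
[\eta,g]=-\sum_cg(c)\Res_c\frac{\eta\,\theta}{dW},\qquad
\ip{f,g}'=-\sum_cf(c)g(c)\Res_c\frac{\theta^2}{dW}.
\]

\emph{These are polynomials in $s$.} Since $\cI=\cA I_1$, it suffices to
consider $\sum_c\Res_c(a\,\eta\,\eta_\alpha/dW)$ with $a$ regular on $\cN$.
The numerator is divisible by the base divisor of $dW$. Indeed, at a puncture
$dW$ has a double pole, and elsewhere $\eta_\alpha$ is a regular combination
of $dx$ and $dy$. The sum of residues is therefore regular wherever
$\cN\to\mathbb A^4$ is finite. By Lemma~\ref{l:punct} this is so for all
$s\neq0$, and the assertion follows.

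As $\ip{\cdot,\cdot}$ is perfect, $\ip{f,g}'=\ip{\Psi f,g}$ for an
$\cA$-linear endomorphism $\Psi$ of $\cI$. Both pairings have degree $-3$, so
$\Psi$ has degree zero and its characteristic polynomial has coefficients in
$\oK$. Over $\Omega$, the ideal $\cI$ splits according to the characters. Each
critical point contributes a line, on which $\Psi$ is a nonzero scalar, and
$\Psi$ vanishes on the other summands. The scalars lie in $\oK$ and are
conjugate over $\oK(s)$, since $\cN$ is irreducible. They thus have a common
value $\kappa$, and
\[
\cI=\cI'\oplus\cI'',\qquad \cI'=\ker\Psi,\quad \cI''=\ker(\Psi-\kappa),
\]
is a splitting into graded ideals.

\emph{We show that $\cI'=0$.} By Lemma~\ref{l:div}, $\cI'$ vanishes at every
generic point of $\{D_3=0\}$ lying over $s_1=0$: such a point lies on just one
component, which is generically reduced and is either principal or
$\Spec\cA/\cI$. So $D_3$ is invertible on the localization of $\cI'$ at the
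prime $(s_1)$. By Lemma~\ref{l:bat}, the operator $D_1$ on $\cI'$ is then
divisible by $s_1$. In the same way $D_i=s_iY_i$ on $\cI'$ for each $i$, where
the $Y_i$ have degree zero and $Y_1Y_3=Y_2Y_4=1$. Let $\xi'_1,\xi'_2$ be the
components of $\xi_1,\xi_2$ in $\cI'$. The component of $\xi_1\xi_2$ can be
computed in two ways:
\[
(s_2Y_2-s_4Y_4)\,\xi_1'=(s_1Y_1-s_3Y_3)\,\xi_2' .
\]
The elements $Y_i\xi'_n$ have degree one, so they lie in $I_1\otimes\oK$.
Comparison of the coefficients of $s_2$ gives $\xi_1'=0$. Hence
$\xi_1\in\cI''$, and $\xi_1$ annihilates $\cI'$. But it acts there as
$s_1Y_1-s_3Y_1^{-1}$, which is injective because the eigenvalues of $Y_1$ are
constants. So $\cI'=0$.

Now $\ip{\cdot,\cdot}'=\kappa\ip{\cdot,\cdot}$. The residue theorem for
$s_1x\,\eta_\alpha\eta_\beta/dW$ gives
$\ip{\alpha,\beta D_1}'=-\sum\alpha_j\beta_j$, summed over side $1$. By the
divisor axiom and Proposition~\ref{p:coh}(iii), this is also
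$\ip{\alpha,\beta D_1}$. Hence $\kappa=1$, which proves \eqref{res} and the
injectivity of $\alpha\mapsto\eta_\alpha$.

Given $\eta\in\Omega^1_{\log}$, the polynomial functional $[\eta,\cdot]$
equals $\ip{f,\cdot}$ for some $f\in\cI$ of degree one. Then $\eta_f=\eta$ at
the critical points. These are generic points of $C$, so $\eta_f=\eta$.
Finally, if $N$ is the number of legs, then $\dim I_1=b_2(X)+N-1$, while
$\dim\Omega^1_{\log}$ is the genus plus $N-1$. \qed

\subsection{The three-point function}
We rewrite \eqref{res} in a form which does not involve $W$. Fix
$\gamma\in H^2(V)$, and let $\del$ be any extension of $\del_\gamma$ to the
function field of $C$. For each point $c$ choose an extension $\del_c$ which
preserves the local ring at $c$. At a puncture on side $i$, take the unique
extension with $\del_cD_i=0$. Each $\del-\del_c$ is a rational vector field,
and
\begin{equation}\label{KS}
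\ip{\alpha,\beta\gamma}=\sum_{c\in C}\Res_c\
\eta_\alpha\eta_\beta\,(\del-\del_c)\qquad(\alpha,\beta\in I_1).
\end{equation}
Indeed, the right side is independent of the choices of $\del_c$, and by the
residue theorem it is independent of $\del$. For the extension with
$\del W=0$ we have $\del-\del_c=-\del_cW/dW$. Only the critical points
contribute, and \eqref{KS} reduces to \eqref{eigen} and \eqref{res}.

\section{The degeneration of the curve}\label{s:graph}

\subsection{The dual graph}
Let $\Bbbk$ be the algebraic closure of $\C(G_0)$. Elements of $\oK$ are
Puiseux series over $\Bbbk$ in $\tau=Q^{A_0/\omega(A_0)}$. Every $\del_\alpha$
acts term by term, and $\del_\omega=\tau\,d/d\tau$.

Over a finite extension of $K$, the curve $C$, marked at its punctures, has a
unique stable model $\cC$~\cite{Knu}. Let $\cG$ be the dual graph of the
special fibre. It has a vertex $v$ for each component $C_v$, a leg for each
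puncture, and an edge of length $\ell$ for each node with local equation
$zz'=\tau^\ell$.

We map $\cG$ to the plane in the usual way (see~\cite{BPR}). Along $C_v$, a
monomial $\chi$ in $D_1,D_2$ has a \emph{leading term}
$\tau^as^n\bar\chi$, where $\bar\chi$ is a nonzero rational function on $C_v$
with zeros and poles only at nodes and marked points. Write $\val_v\chi$ for
the valuation of $\tau^as^n$. For an edge or leg $e$ leaving $v$, put
\[
m(v)=(R-\val_vD_1,\ R-\val_vD_2),\qquad
u_e=-(\ord_e\bar D_1,\ \ord_e\bar D_2),
\]
in the basis $\eps_1,\eps_2$. This is a balanced map. Give a leg on side $i$,
attached at $v$, the length $\val_vD_i$, which is its signed distance to that
side. By Lemma~\ref{l:punct} and \eqref{legarea}, the legs of $\cG$ have the
same slopes and moments as those of $\cT$.

If $u_e=(u_1,u_2)$, the monomial $\chi_e=D_1^{-u_2}D_2^{u_1}$ has order zero
at $e$. Let $f_e$ be the value there of its leading term. Then
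\begin{equation}\label{weil}
f_{-e}=f_e^{-1},\qquad \prod_{e\text{ leaving }v}f_e=\pm1,\qquad
f_j=-Q^{L_j}\quad\text{for a leg }j,
\end{equation}
the middle identity being Weil reciprocity on $C_v$.

Call an extension of $\del_\gamma$ to an open subset of $\cC$
\emph{logarithmic} if it preserves the structure sheaf and the ideals of the
marked sections, and satisfies $\del z\in(z)$, $\del z'\in(z')$ at each node.
Such extensions exist locally, because $\del_\gamma\tau\in\Q\tau$. They form a
torsor under the dual of the logarithmic dualizing sheaf, so they exist on any
affine open set. Using them in \eqref{eta}, we see that $\eta_\alpha$ is a
section of the logarithmic dualizing sheaf of $\cC$. The residues of its
reduction $\bar\eta_\alpha$ form the $\Bbbk$-valued flow
\begin{equation}\label{r}
r_e(\alpha)=\del_\alpha\log f_e .
\end{equation}

\begin{prop}\label{p:energy}
For $\alpha,\beta\in I_1$ we have
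$\int\alpha\beta\omega=-\bigl(r(\alpha),r(\beta)\bigr)_\cG$.
\end{prop}

\subsubsection{Proof}
Apply \eqref{KS} with $\gamma=\omega$, taking $\del$ logarithmic on an affine
open set which contains all nodes and marked points of the special fibre. Then
reduce modulo the maximal ideal. The left side becomes
$\int\alpha\beta\omega$. Since $\del_\omega$ is trivial on $\Bbbk$, the
derivation $\del$ reduces to a rational vector field $\bar\del$ on each $C_v$.

The points of $C$ specializing to a node contribute nothing. Those
specializing to a smooth unmarked point contribute the residue of
$\bar\eta_\alpha\bar\eta_\beta\bar\del$ there. At the marked point $j$ on side
$i$, use the local coordinate $z$ for which $D_i=\tau^as_i/z$. Then
$\del_cz=\ell_jz$, so the contribution is the residue of
$\bar\eta_\alpha\bar\eta_\beta\bar\del$ minus $\ell_j\alpha_j\beta_j$.

By the residue theorem, these residues add up to minus the sum of the residues
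at the nodes. At a node $e$ we have $\del z/z+\del z'/z'=\ell_e$, so the two
residues there add up to $\ell_er_e(\alpha)r_e(\beta)$. \qed

\subsection{Flows}
A flow is \emph{harmonic} if it is orthogonal to all cycles. Each current
extends to a unique harmonic flow, and this is the unique extension of least
energy.

\begin{prop}\label{p:flows}
Every $C_v$ is rational, and $r$ is an isomorphism from $I_1$ to the space of
$\Q$-valued flows on $\cG$. It takes $H^2(X)$ onto the cycles, and a current
in $\cF$ to its harmonic extension.
\end{prop}

\subsubsection{Proof}
For $\alpha,\beta\in H^2(X)$, the flows $r(\alpha),r(\beta)$ are cycles, and
\begin{equation}\label{isom}
\bigl(r(\alpha),r(\beta)\bigr)=-2\,\alpha\cdot\beta
\end{equation}
by Propositions~\ref{p:coh}(i) and~\ref{p:energy}. The intersection form is
nondegenerate, so $b_1(\cG)\geq b_2(X)$. But $b_2(X)$ is the genus of $C$.
Hence all $C_v$ are rational and $r(H^2(X))$ spans the cycles over $\Bbbk$.

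For $\alpha,\beta,\gamma\in H^2(X)$, the expression
$(\del_\gamma r(\alpha),r(\beta))$ is symmetric in $\gamma,\alpha$ by
\eqref{r}, and skew in $\alpha,\beta$ by differentiating \eqref{isom}. It
therefore vanishes, and $\del_\gamma r(\alpha)=0$. In particular
$\del_\alpha\log f_e$ is killed by $\del_\alpha$.

On $\Bbbk$, the derivation $\del_\alpha$ is a rational multiple of
$\zeta\,d/d\zeta$, where $\zeta$ belongs to a basis of the monomials of $G_0$.
If an algebraic function $f$ of $\zeta$ has $\zeta f'/f$ constant, its Puiseux
expansion shows that $f$ is a constant multiple of a rational power of
$\zeta$. Hence $r_e(\alpha)\in\Q$.

For $\alpha\in\cF$, the flow $r(\alpha)$ has the values $\alpha_j$ on the
legs, and is harmonic by Propositions~\ref{p:coh}(i) and~\ref{p:energy}. It is
rational because the lengths are. \qed

\begin{lem}\label{l:nondeg}
No edge of $\cG$ has slope zero, and the slopes at each vertex span the plane.
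An automorphism of $\cG$ which fixes every flow is the identity.
\end{lem}

\subsubsection{Proof}
If $u_e=0$ then $f_e=1$, so every flow vanishes on $e$. Suppose that some
component of $\cG\smallsetminus\{v\}$ contains no leg. By the maximum
principle $m$ is constant on it, so every flow vanishes there. But all vertices
are at least trivalent, by stability, so its closure supports a nonzero cycle.
This contradiction shows that $\cG$ has no loops and becomes $2$-connected
when the ends of its legs are identified to a point.

It follows that any values with sum zero on the edges at a vertex extend to a
flow. So $u_e\neq0$ for every $e$. If the slopes at $v$ were multiples $n_eu$
of one vector, the $\chi_e$ would be powers of a single monomial, constant on
$C_v$. Every flow would then be proportional to $(n_e)$ at $v$, which is
impossible at a vertex of valence at least $3$.

By $2$-connectedness, every edge lies on a simple path between two legs. An
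automorphism fixing the unit flow along such a path fixes the path pointwise.
\qed

\medskip
By uniqueness of the stable model, $\mathrm{Gal}(\oK/K)$ acts on $\cG$, with
$f_{\sigma e}=\sigma f_e$. It commutes with the $\del_\alpha$, so it fixes
every flow. Hence
\begin{equation}\label{galois}
\mathrm{Gal}(\oK/K)\text{ acts trivially on }\cG .
\end{equation}

Similarly, extend the automorphism of $\cA$ induced by $\iota$ over $\oK$. It
acts semilinearly on $C$, and so gives an isometry of $\cG$, which we again
call $\iota$. It exchanges the legs $j$ and $\bar\jmath$. Since
$\val_vD_1+\val_vD_3=\omega(B)=2R$, and likewise for $D_2,D_4$, we have
$m\circ\iota=-m$. By \eqref{eta} it takes $\eta_\alpha$ to
$\eta_{-\iota^*\alpha}$, so it acts by $-1$ on cycles. By
Lemma~\ref{l:nondeg} it is an involution, and its quotient is then a tree.
Thus $\cG$ is hyperelliptic, in a sense close to that of~\cite{BN}.

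\subsection{The ladder}
Call an edge a \emph{rung} if $\iota$ reverses it.

\begin{prop}\label{p:ladder}
Removing the rungs from $\cG$ leaves two trees $T$ and $\iota T$. The tree $T$
consists of a subtree with legs $J$, a subtree with legs $J'$, and a path
joining a vertex $o$ of the first to a vertex $o'$ of the second. All rungs
meet $T$ at interior vertices of this path.

Oriented from $o$ to $o'$, the edges of the path have moment $1$; the first
has slope $-w$ and the last has slope $w'$. A rung at $v$ has slope
$-\rho\,m(v)$ and length $2/\rho$, for some positive integer $\rho$.
\end{prop}

\subsubsection{Proof}
By Propositions~\ref{p:coh}(ii) and~\ref{p:energy}, harmonic extensions of
currents satisfy
\begin{equation}\label{electric}
(\alpha,\beta)_\cG=(\alpha,\beta)_\cT\qquad\text{whenever}\quad
\textstyle\sum_{J\cup\bar J}\alpha_j=0 .
\end{equation}
We use this to compare the two graphs as electrical networks.

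\emph{The two halves.} The fixed set $\Phi$ of $\iota$ maps to the origin, so
it is finite by Lemma~\ref{l:nondeg}. Since $\cG/\iota$ is a tree, $\Phi$ is
nonempty and the components of $\cG\smallsetminus\Phi$ are trees, exchanged in
pairs. Each contains a leg, for otherwise $m$ would vanish on it.

For $i\in J\cup J'$ let $\alpha^i$ be the current equal to $1$ on $i$, to $-1$
on $\bar\imath$ and to zero elsewhere. Its harmonic extension is the gradient
of a potential $\psi$ which is odd under $\iota$, and so vanishes on $\Phi$.
By the maximum principle, $\psi$ is positive at the vertices of the component
containing $i$ and nonpositive at all others. For $j\neq i$ in $J\cup J'$, the
number $(\alpha^i,\alpha^j)_\cG$ is twice the value of $\psi$ at the vertex of
$j$. It is positive by \eqref{electric}, because in $\cT$ the two flows share
the central edge and never run in opposite directions. Hence $J\cup J'$ lies in
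one component, and $\cG\smallsetminus\Phi$ has only two components. The points
of $\Phi$ are therefore leaves of $\cG/\iota$, that is, midpoints of rungs.
This defines $T$.

\emph{The outer subtrees.} Let $T_J\subset T$ be the union of the paths
between legs of $J$. Let $\alpha$ be a current supported on $J$, and let
$\nu$ be its extension to a flow in $T_J$. In $\cT$, and hence in $\cG$, the
current $\alpha$ is orthogonal to every current vanishing on $J$. In
particular $\alpha+\iota\alpha$ and $\alpha-\iota\alpha$ have equal energy.
The harmonic extension of the first is invariant, so it vanishes on the rungs
and equals $\nu+\iota\nu$. The extension $\nu-\iota\nu$ of the second has the
same energy, so it is harmonic too. Thus $\nu$ is harmonic, and it is
orthogonal to every flow which vanishes on the legs $J$.

Suppose that edges outside $T_J$ were attached at two distinct vertices
$v,v'$ of $T_J$. From each of these we can reach a leg outside $J$ without
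returning to $T_J$. This gives a flow vanishing on $J$ whose restriction to
$T_J$ is the unit flow along $[v,v']$. It is not orthogonal to the unit flow
along a path in $T_J$ containing $[v,v']$, a contradiction. So $T_J$ is
attached to the rest of $\cG$ at a single vertex $o$. Define $T_{J'}$ and $o'$
in the same way.

\emph{The path.} Let $v$ be a vertex of the path $[o,o']$, which for the
moment might be a point. Consider a branch of $\cG\smallsetminus\Phi$ at $v$
which lies neither in this path nor in $T_J\cup T_{J'}$. All its ends are in
$\Phi$, so $m$ maps it into the segment from $m(v)$ to $0$. By
Lemma~\ref{l:nondeg} it contains no vertex, so it is half of a rung.

Rungs have moment zero. The edges of $T_J$ leaving $o$ have total slope $w$
and total moment $-1$, since this is true of the legs $J$. Hence all edges of
the path have moment $1$. At each of its vertices, including $o$ and $o'$,
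there is thus a vector $c\in M$ with $m(v)\wedge c=1$. The slope of a rung at
$v$ is $u=-\rho\,m(v)$ with $\rho>0$, and $\rho=-u\wedge c$ is an integer. The
length of the rung is $2/\rho\leq2$.

Finally, choose $i,j\in J$ whose paths to $o$ meet only at $o$. Then
$(\alpha^i,\alpha^j)_\cG$ is the least energy of a unit flow from $\iota o$ to
$o$. A rung at $o$ would make this at most $2$, whereas
$(\alpha^i,\alpha^j)_\cT>2$ by \eqref{long}. So there is no rung at $o$, nor
at $o'$. As there is at least one rung, $o\neq o'$. Balancing at $o$ and $o'$
gives the slopes $-w$ and $w'$. \qed

\subsection{Parallel rungs}
The next proposition is the step which excludes spheres of self-intersection
$-2$.

\begin{prop}\label{p:tri}
Each interior vertex of the path carries exactly one rung.
\end{prop}

\subsubsection{Proof}
There is at least one, by stability. Suppose that $v$ carries $n\geq2$ rungs.
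They all end at $\iota v$, and their slopes are $b_1u,\ldots,b_nu$, with $u$
primitive and $b_i>0$. Choose $\alpha\in H^2(X)$ such that $r(\alpha)$ is the
cycle going out along the first rung and back along the second. We have
$\int\alpha^3=0$ by Proposition~\ref{p:coh}(i). We shall see that the
reduction of \eqref{KS}, with $\beta=\gamma=\alpha$, is nonzero.

Choose a basis $\chi,U$ of the monomials in $D_1,D_2$ such that, at the $i$th
rung on $C_v$, the order of $\chi$ is zero and that of $U$ is $b_i$. After
multiplying $U$ by a power of $\chi$, we may assume that $U$ has nonzero order
along every edge and leg. Take a coordinate $z$ on $C_v$ with the two edges of
the path at $0$ and $\infty$, scaled so that
\[
\bar\chi=z^d,\qquad \bar U=c\,z^{d'}\prod_{i=1}^n(z-z_i)^{b_i},\qquad d\neq0 .
\]
All the $\del_\alpha\log f_e$ are rational. Applied to the rungs and then to
the edge at $0$, this shows that $\del_\alpha\log z_i$ and $\del_\alpha\log c$
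are rational. Our choice of $\alpha$ gives
\begin{equation}\label{moves}
\del_\alpha\log(z_1/z_2)=(1/b_1+1/b_2)/d\neq0 .
\end{equation}

In \eqref{KS} take the extension with $\del U=0$. It is logarithmic near the
nodes and marked points, since $d\log U$ generates the logarithmic dualizing
sheaf there. The form $\bar\eta_\alpha$ vanishes except on $C_v$ and
$C_{\iota v}$, and on $C_v$ it is $dz/(z-z_1)-dz/(z-z_2)$. Let $\del_0$ be the
extension of $\del_\alpha$ to $\Bbbk(z)$ which kills $z$. Then $C_v$
contributes the sum of the residues of
\[
-\bar\eta_\alpha^{\,2}\;\frac{\del_0\log U}{d\log U}
\]
at the zeros of $d\log\bar U$, where $U$ now stands for its leading term. The
only other poles are at $z_1$ and $z_2$. Let $U_i$ be the coefficient of
$(z-z_i)^{b_i}$ in the expansion of $U$ at $z_i$. Near $z_i$,
\[
\frac{\del_0\log U}{d\log U}=\Bigl(-\del_\alpha z_i+
\frac{\del_\alpha\log U_i}{b_i}\,(z-z_i)+\cdots\Bigr)\frac{d}{dz}.
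\]
By the residue theorem, the contribution of $C_v$ is therefore
\[
\del_\alpha\log\bigl((z_1-z_2)^2\,U_1^{1/b_1}U_2^{1/b_2}\bigr).
\]
The same calculation applies to $C_{\iota v}$, with $U^{-1}$ in place of $U$
and points $z'_i$ in place of $z_i$. Altogether we find
\[
0=\text{constant}+\sum_{i<j}n_{ij}\,\del_\alpha\log
\bigl((1-z_i/z_j)(1-z'_i/z'_j)\bigr),\qquad n_{ij}\geq0,\quad n_{12}>0 .
\]
As in the proof of Proposition~\ref{p:flows}, $\del_\alpha$ is a multiple of
$\zeta\,d/d\zeta$. After replacing $\zeta$ by a root, each ratio $z_i/z_j$ and
$z_i'/z_j'$ is a constant times an integer power of $\zeta$. By \eqref{moves},
$1-z_1/z_2$ vanishes at some nonzero value of $\zeta$. The sum has a pole
there, since the $n_{ij}$ all have the same sign. This is a contradiction.
\qed

\subsection{Integrality}

\begin{prop}\label{p:int}
Every rung has $\rho=1$. If $\alpha\in I_1$ is an integral class, then
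$r(\alpha)$ is an integer flow.
\end{prop}

\subsubsection{Proof}
By \eqref{galois}, each $f_e$ is Galois invariant. It is thus a monomial $Q^A$,
with $A\in H$, times an element of $\C(G_0)$. A rational function of $\zeta$
with constant logarithmic derivative is a multiple of an integer power of
$\zeta$. This proves the second statement.

Consider the rung at $v$, and let $e$ be the edge of the path which leaves $v$
in the direction of $o$. There is a unique coordinate $z$ on $C_v$ with the
rung at $0$, the edge $e$ at $1$ and the third edge at $\infty$. Define $z'$
on $C_{\iota v}$ in the same way. Lift $z,z'$ to local coordinates at the
node, with $zz'\in\oK$. The leading term $t$ of this product is independent of
the lifts, so it lies in $K$ by \eqref{galois}.

The edge $e$ has moment $-1$, so $\chi_e$ has order $\pm\rho$ along the rung.
Also $\chi_{\iota e}=\chi_e^{-1}$. The leading terms of $\chi_e$ on $C_v$ and
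$C_{\iota v}$ are therefore $f_ez^{\pm\rho}$ and
$f_{\iota e}^{-1}(z')^{\mp\rho}$. Comparison at the node gives
$t^{\mp\rho}=f_ef_{\iota e}$.

The edges $e$ and $\iota e$ separate $J\cup\bar J$ from the other legs. By
\eqref{weil} and Proposition~\ref{p:coh}(ii),
\[
f_ef_{\iota e}=\pm\prod_{j\in J\cup\bar J}f_j=\pm Q^{-F}.
\]
So $Q^F$ is a $\rho$th power in $K$, and $F$ is divisible by $\rho$ in $G$. By
Proposition~\ref{p:coh}(v), $\rho=1$. \qed

\section{Proofs of the main theorems}\label{s:proofs}

Theorem~\ref{thmA} is a special case of Theorem~\ref{thmC}, since an AH
Einstein metric can be scaled so that its sectional curvatures tend to $-1$.
We prove Theorem~\ref{thmC} in four steps.

\subsection{The continued fraction}
Let $v_0,\ldots,v_k$ be the interior vertices of the path, so that
$k=b_1(\cG)=b_2(X)$. Let $c_0,\ldots,c_{k+1}$ be the slopes of its edges, and
let $\ell_j>0$ be the length of $[v_{j-1},v_j]$. Balancing at $v_j$ gives
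$m(v_j)=c_{j+1}-c_j$. Since $m(v_j)\wedge c_j=1$ and
$m(v_j)-m(v_{j-1})=\ell_jc_j$, we obtain
\[
c_{j+1}\wedge c_j=1,\qquad c_{j-1}+c_{j+1}=(2+\ell_j)\,c_j .
\]
As $c_j$ is primitive, $e_j:=2+\ell_j$ is an integer, and $e_j\geq3$.

The recursion gives $c_{k+1}=Pc_1-P'c_0$, where $P/P'=[e_1,\ldots,e_k]$ in
lowest terms and $0\leq P'<P$. (For $k=0$ read $P=1$, $P'=0$.) In the original
coordinates $c_0=(-p,0)$ and $c_{k+1}=(0,p)$. Hence
$P=c_{k+1}\wedge c_0=p$, and $c_1=(-P',1)$. The condition $c_1\in M$ says that
$P'\equiv q\bmod p$, so $P'=q$. Thus $[e_1,\ldots,e_k]$ is the expansion
\eqref{cf}, and all its entries are at least $3$.

\subsection{The intersection form}
The integer cycles of $\cG$ have a basis consisting of the $k$ squares of the
ladder. Rungs have length $2$, so the $j$th square has energy
$4+2\ell_j=2e_j$, and adjacent squares have product $-2$. With $-\frac12$
times the energy form, the integer cycles thus form the intersection lattice
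$\Lambda$ of $X_{p,q}$, whose determinant is $\pm p$.

By \eqref{isom} and Proposition~\ref{p:int}, the map $r$ embeds the
intersection lattice $\Lambda_X$ of $X$ isometrically in $\Lambda$, with finite
index. On the other hand, the exact sequence
\[
H_2(X;\Z)\to H_2(X,\del X;\Z)\to H_1(\del X;\Z)\to H_1(X;\Z)
\]
shows that $|\det\Lambda_X|\leq p$, with equality only if the last map is
zero. Hence $r$ is an isometry from $\Lambda_X$ onto $\Lambda$, and
$H_1(\del X;\Z)\to H_1(X;\Z)$ vanishes.

\subsection{The fundamental group}
We claim that $\pi_1(\del X)\to\pi_1(X)$ is onto. If not, the covering of $X$
corresponding to the image has at least two boundary components. Each is a
quotient of $S^3$ by a subgroup of $\Gamma$. Close up every end of the twistor
space of this covering as in \S\S\ref{ss:split}--\ref{ss:V}; the construction
also works for the trivial subgroup. The result may be noncompact, but it is
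assembled from finitely many local models and so has bounded geometry. By
monotonicity, holomorphic curves of bounded area which meet a compact set stay
in a compact set. The number of spheres in a given class through a point is
therefore defined, and independent of the point.

Take the class $B$ of a ruling in one cap. Near the divisor $S$ of that cap the
number is $1$, as in Lemma~\ref{l:bat}. Now put the point on the corresponding
divisor $S'$ of another cap. Since $B\cdot S'=0$, a stable map through this
point lies in $S'$. It cannot then meet the divisor $D_1$ of the first cap,
although $B\cdot D_1=1$. So the number is $0$, a contradiction.

Thus $\pi_1(X)$ is a quotient of the cyclic group $H_1(\del X;\Z)$, and it is
trivial by the previous step.

\subsection{The homeomorphism}
We use the following theorem of Boyer~\cite[0.7 and 0.8]{Boy}. Let $X,X'$ be
compact simply connected oriented smooth $4$-manifolds with the same boundary
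$Y$, a rational homology sphere. Suppose that an isometry of their
intersection forms induces the identity on $H^2(Y;\Z)$. Then the identity of
$Y$ extends to a homeomorphism $X\to X'$.

Since all $e_j\geq3$, the manifold $X'=X_{p,q}$ carries an AH Einstein metric
with $W^+=0$~\cite{CS}. Our arguments apply to it, with the same tree $\cT$,
and give the same ladder. This identifies both intersection lattices with
$\Lambda$, and both $H^2(X;\Z)$ and $H^2(X';\Z)$ with $\Lambda^*$.

Let $\beta\in H^2(X;\Z)$ and $\beta'\in H^2(X';\Z)$ have the same restriction
to the boundary. By Proposition~\ref{p:coh}(v), their pull-backs to the twistor
spaces have integral extensions $\tilde\beta,\tilde\beta'$ with the same
values on the legs. By Proposition~\ref{p:int}, $r(\tilde\beta)$ and
$r(\tilde\beta')$ restrict to integer flows on the ladder. They agree on its
four end edges, so they differ by an integer cycle. Moreover
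Proposition~\ref{p:energy} gives
$(r(\tilde\beta),r(\alpha))=-2\,\beta\cdot\alpha$ for $\alpha\in\Lambda_X$, and
likewise for $\beta'$. Hence $\beta-\beta'\in\Lambda$. The isometry therefore
induces the identity on $H^2(\del X;\Z)=\Lambda^*/\Lambda$, and Boyer's theorem
completes the proof of Theorems~\ref{thmA} and~\ref{thmC}. \qed

\subsection{Proof of Theorem~\ref{thmB}}
If $c_1<0$, the resolution is minimal with all $e_j\geq3$, and the metrics are
those of~\cite{CS}.

Conversely, suppose that a resolution carries an AH SDE metric, and orient it
so that $W^+=0$. The conformal infinity is a closed $3$-manifold whose
fundamental group is that of the end, namely $\Gamma$. It is therefore a lens
space, by Perelman's theorem~\cite{MT}. By Theorem~\ref{thmA}, there are
integers $a_1,\ldots,a_n\geq3$ such that minus the intersection form is
\[
\sum_{j=1}^n(a_j-2)x_j^2+\sum_{j=0}^n(x_j-x_{j+1})^2,\qquad x_0=x_{n+1}=0 .
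\]
On a nonzero integer vector the first sum is at least $1$ and the second is at
least $2$. In particular the intersection form is negative definite, so the
orientation is the complex one. Every exceptional curve is smooth and rational,
and we have just seen that its self-intersection is at most $-3$. By
adjunction, $c_1<0$. \qed

\end{document}
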